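\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}
\title{Equivariant cap products and the Hofer--Zehnder conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hofer--Zehnder conjecture for strongly non-degenerate Hamiltonian diffeomorphisms of closed monotone symplectic $2n$-manifolds with minimal Chern number at least $n-1$. No assumption is made on quantum cohomology. The result covers all monotone $4$-manifolds, all cubic hypersurfaces and all intersections of two quadrics. As an application, we obtain the Conley conjecture for strongly non-degenerate maps of $S^2\times T^2$ and of the other ruled surfaces of positive genus. The main tool is a Hamiltonian Floer-theoretic version of Chen's $\Z/p$-equivariant cap product.
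\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Let $\phi$ be a Hamiltonian diffeomorphism of a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$. Write $P_k(\phi)$ for the set of fixed points of $\phi^k$ whose orbits are contractible. If these are non-degenerate, Floer theory gives $|P_k(\phi)|\geq\dim H^*(M)$. Hofer and Zehnder \cite{HZ} conjectured that a map with more fixed points than this bound requires must have infinitely many periodic points. The known cases fall into two groups.
\begin{enumerate}[label=\arabic*)]
\item On many manifolds \emph{every} Hamiltonian diffeomorphism has infinitely many periodic points. This is the Conley conjecture. For symplectically aspherical manifolds it was proved by Salamon and Zehnder \cite{SaZ} under a non-degeneracy assumption, and by Hingston \cite{Hi} (for tori) and Ginzburg \cite{Gi} without it. Ginzburg and G\"urel \cite{GG2} extended it to all manifolds having no sphere on which both $\omega$ and $c_1$ are positive.
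\item For $S^2$ the conjecture is a theorem of Franks \cite{Fr}. Shelukhin \cite{She1} proved it for monotone manifolds whose even quantum cohomology is semisimple. Atallah and Lou \cite{AL} treated semipositive manifolds under the same hypothesis. Bai and Xu \cite{BX} treated toric manifolds, where semisimplicity holds after a bulk deformation.
\end{enumerate}
A manifold with odd cohomology never satisfies the semisimplicity hypothesis. Indeed, if $\eta,\eta'$ are odd classes with $\int_M\eta\eta'\neq0$, then $\eta\star\eta'$ is a nonzero even class of square zero, and this persists under bulk deformation. Thus the cubic threefold and $S^2\times T^2$ lie outside both groups, and to our knowledge the conjecture has been open for them even for non-degenerate maps.

\subsection{Main results}
Throughout, $M$ is \emph{monotone}: after rescaling, $[\omega]=c_1$ on $\pi_2(M)$, and $c_1(\pi_2(M))=N\Z$ with $N\geq1$. We call $\phi$ \emph{strongly non-degenerate} if, for all $k\geq1$, every point of $P_k(\phi)$ is a non-degenerate fixed point of $\phi^k$.

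\begin{thm}\label{main}
Assume $N\geq n-1$. Let $\phi$ be strongly non-degenerate, and suppose that $\bigcup_kP_k(\phi)$ is finite. Then
\[
|P_k(\phi)|=\dim H^*(M;\mathbb F_p)
\]
for every $k\geq1$ and every odd prime $p$.
\end{thm}

Taking $p$ large gives the Hofer--Zehnder conjecture in this setting.

\begin{cor}\label{hz}
Assume $N\geq n-1$. A strongly non-degenerate Hamiltonian diffeomorphism with more than $\dim H^*(M;\mathbb Q)$ contractible fixed points has infinitely many periodic points.
\end{cor}

Applying Theorem \ref{main} to a covering space gives cases of the Conley conjecture on manifolds that are covered by holomorphic spheres.

\begin{cor}\label{conley}
Assume $N\geq n-1$ and $H^1(M;\mathbb F_p)\neq0$ for some odd prime $p$. Then every strongly non-degenerate Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
\end{cor}

These results do not settle the conjecture in full. They say nothing about $N<n-1$, and, unlike \cite{She1}, they do not allow degenerate periodic points. Remark \ref{limits} locates the use of both hypotheses.

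\subsection{Relation to the equivariant cap product}
Chen \cite{Che1} defined an action of Hochschild cohomology on $\Z/p$-equivariant Hochschild homology by inserting $p$ copies of a class in cyclically symmetric positions, and showed that for Fukaya categories it recovers the quantum Steenrod operations of \cite{SW}; see also \cite{Che2}. This \emph{$\Z/p$-equivariant cap product} is Frobenius linear and multiplicative, it involves no negative powers of the equivariant parameter $t$, and at $t=0$ it is the action of the $p$-th power.

We construct the same operation on the Floer complexes of the iterates of $\phi$, and play these properties against each other. Once $t$ is inverted, the cap product with $u$ is conjugate to the Frobenius twist of multiplication by $u$. The conjugating matrices have leading powers of $t$ determined by Conley--Zehnder indices. If $u^p=0$, only positive powers of $t$ can occur in certain minors, and an inequality between indices follows (Proposition \ref{index}).

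The proof of Theorem \ref{main} then runs as follows. When there are finitely many periodic points, they separate into \emph{levels}, and each level $a$ has a ring $\HH_a$ built from all positive and negative iterates. The index inequality shows that the unit of quantum cohomology is a sum of products of classes of opposite iterates taken from these rings (Theorem \ref{invert}). This replaces semisimplicity: it bounds the boundary depth of all iterates, and that forces the Floer differential to vanish.

Several ingredients come from earlier work. The final step, which opposes bounded boundary depth to growth under $p$-th iteration, is Shelukhin's strategy \cite{She1}, in the form given by \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}. Levels are values of the augmented action of \cite{GG1,GG2}. Constant pairs of pants were used in \cite{CGG2}, and Steenrod squares were used to constrain the indices of pseudo-rotations in \cite{She2,CGG3}. The bound on boundary depth is modelled on \cite{KS}.

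\subsection*{Organization}
Section 2 fixes conventions and defines the level rings. Section 3 constructs the equivariant cap product and proves the index inequality. Section 4 proves Theorem \ref{invert}, and Section 5 deduces Theorem \ref{main}. Section 6 proves Corollary \ref{conley} and lists examples.

\section{Floer cohomology of iterates}
Fix an odd prime $p$ and put $\kk=\overline{\mathbb F}_p$. Let $\phi$ be strongly non-degenerate, with $P=\bigcup_kP_k(\phi)$ finite. Since $\dim H^*(M;\kk)\leq|P_k(\phi)|\leq|P|$, it is enough to prove $|P|=\dim H^*(M;\kk)$. We may therefore replace $\phi$ by a positive iterate whenever convenient. We do so first to arrange that $P_k(\phi)=P$ for all $k$. The hypothesis $N\geq n-1$ is not used until Section 4.2.

\subsection{Action and index}
Let $H:\R/\Z\times M\to\R$ generate $\phi$. For $k\in\Z\setminus\{0\}$, the Hamiltonian $kH(kt,\cdot)$ generates $\phi^k$, and its contractible orbits are the iterates $x^k$ with $x\in P$.

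We use the conventions of \cite{GG1} for the action $\mathcal A$, the Conley--Zehnder index $\mu$ and the mean index $\Delta$ of a capped orbit. A maximum of a $C^2$-small Hamiltonian has $\mu=n$. Attaching a sphere of Chern number $c$ lowers $\mathcal A$ by $c$, and lowers $\mu$ and $\Delta$ by $2c$. We grade by $|\cdot|=n-\mu$. Fix a capping of each $x\in P$. The \emph{level} of $x$ is
\[
a(x)=\mathcal A(x)-\tfrac12\Delta(x),
\]
and it does not depend on the capping.

Suppose $d\phi_x$ has $2r$ eigenvalues on the unit circle. Let $e^{2\pi i\alpha_{x,1}},\dots,e^{2\pi i\alpha_{x,r}}$ be those of the first kind, with the sign convention that the $\alpha_{x,i}$ are small and positive at a $C^2$-small maximum. They are irrational by strong non-degeneracy. Writing $\{\cdot\}$ for the fractional part, put
\begin{equation}\label{dformula}
d(x,k)=\sum_{i=1}^r\{k\alpha_{x,i}\}+\frac{n-r}2 .
\end{equation}
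Then $0<d(x,k)<n$ and $d(x,-k)=n-d(x,k)$. The iteration formula for the index \cite{SaZ,Lo} says that $|x^k|+\Delta(x^k)=2d(x,k)$ for every capping of $x^k$. Hence the number
\begin{equation}\label{ell}
\ell(x^k):=\mathcal A(x^k)+\tfrac12|x^k|=k\,a(x)+d(x,k)
\end{equation}
is independent of the capping, and
\begin{equation}\label{degree}
|x^k|\equiv2d(x,k)-k\Delta(x)\pmod{2N}.
\end{equation}

We set the Novikov variable equal to $1$. The Floer complex $(CF(k),\partial)$ of $\phi^k$ is then a $\Z/2N$-graded $\kk$-vector space with basis $\{x^k\}_{x\in P}$. We call $k$ its \emph{weight}. Let $CF(0)$ be a Morse complex of $M$, with $\ell$ equal to half the degree on generators. For a chain, $\ell$ is the maximum over the generators that occur, and $\ell(0)=-\infty$. On tensor products of generators $\ell$ is additive.

The differential has degree $1$ and, for $k\neq0$, strictly lowers the action. So there is a largest $\beta(k)\in(0,\infty]$ such that
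\begin{equation}\label{beta}
\ell(\partial c)\leq\ell(c)+\tfrac12-\beta(k)\qquad\text{for all }c\in CF(k).
\end{equation}
It is the least energy $\ell(x^k)+\frac12-\ell(y^k)$ of a nonzero matrix coefficient of $\partial$. It does not depend on the almost complex structure, since continuation maps preserve $\ell$.

Let $QH$ be $H^*(M;\kk)$ with the quantum product, graded by $\Z/2N$. The PSS isomorphism \cite{PSS} identifies the cohomology of every $CF(k)$ with $QH$.

\subsection{Operations}
Let $\Sigma$ be a sphere with input ends of weights $k_1,\dots,k_r$ and one output end of weight $\sum k_j$. Choose $\psi:\Sigma\to\R/\Z$ equal to $kt$ on each cylindrical end of weight $k$. An end of weight $0$ is a marked point carrying a Morse half-trajectory. The Hamiltonian connection $H(\psi,\cdot)\,d\psi$ is flat. So the energy of a solution of Floer's equation is the total action of the inputs minus that of the output.

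Counting rigid solutions over an $i$-dimensional family of domains and auxiliary data gives a map of degree $-i$ satisfying
\begin{equation}\label{estimate}
\ell(\text{output})\leq\sum\ell(\text{inputs})-\tfrac i2 .
\end{equation}
As usual, transversality is achieved by a small perturbation, and monotonicity excludes bubbling in moduli spaces of dimension at most one. For fixed weights the possible action differences form a discrete set, so \eqref{estimate} holds exactly once the perturbation is small. If all weights are nonzero, a term realizing equality in \eqref{estimate} comes from solutions close to a horizontal section $z\mapsto\phi_H^{\psi(z)}(x)$. All its inputs and its output are then iterates of a single $x\in P$.

We use the following standard facts \cite{PSS,EP}.
\begin{enumerate}[label=F\arabic*)]
\item The pair-of-pants product $CF(k)\otimes CF(l)\to CF(k+l)$ induces the quantum product on $QH$. It is associative, and unital with unit in $CF(0)$, up to homotopies that satisfy \eqref{estimate}.
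\item For $k\neq0$, the complex $CF(-k)$ is dual to $CF(k)$, with $x^{-k}$ dual to $\pm x^k$. This pairing is homotopic to $(b,c)\mapsto\int_Mb\cdot c$ by a homotopy that vanishes when $\ell(b)+\ell(c)<n$.
\end{enumerate}
The next lemma appears in \cite{CGG2} for positive weights. We need it for weights of opposite signs.

\begin{lemma}\label{local}
Suppose $k,l,k+l\neq0$ and $d(x,k)+d(x,l)=d(x,k+l)$. Then $x^k\cdot x^l=\pm x^{k+l}+c$, where $\ell(c)<\ell(x^{k+l})$.
\end{lemma}
\begin{proof}
By \eqref{ell} and \eqref{estimate}, only the zero-energy solutions have to be counted. There is exactly one, the horizontal section through $x$, and by hypothesis it has index zero. Its linearized operator is $\xi\mapsto(\nabla\xi)^{0,1}$, where $\nabla$ is a flat symplectic connection. If $\xi$ is a decaying element of the kernel, Stokes' theorem gives $\int|\nabla\xi|^2=0$. Then $\xi$ is parallel, and so $\xi=0$ by non-degeneracy. The solution is therefore regular and contributes $\pm1$.
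\end{proof}

\subsection{The level rings}
Put $\delta=2pn+2$. Iteration rescales the levels, so we may assume that distinct levels differ by at least $\delta$. For a level $a$ and $k\in\Z$, define
\[
F^a(k)=\{c\in CF(k):\ell(c)<ka+\delta\},\qquad F^a_-(k)=\{c\in CF(k):\ell(c)<ka\}.
\]
For $k\neq0$, these are spanned by the $x^k$ with $ka(x)\leq ka$ and $ka(x)<ka$, respectively. Also $F^a(0)=CF(0)$ and $F^a_-(0)=0$. By \eqref{ell},
\begin{equation}\label{gap}
\ell\leq ka+n\ \text{ on }F^a(k),\qquad \ell\leq ka-|k|\delta+n\ \text{ on }F^a_-(k).
\end{equation}
In particular both are subcomplexes.

\begin{mydef}
The \emph{level complex} is $C_a(k)=F^a(k)/F^a_-(k)$. We write $H_a(k)$ for its cohomology, and $\HH_a=\bigoplus_{k\in\Z}H_a(k)$.
\end{mydef}

Thus $H_a(0)=QH$. For $k\neq0$, the complex $C_a(k)$ has basis $\{x^k:a(x)=a\}$.

Consider an operation with at most $2p$ inputs that satisfies \eqref{estimate}. By \eqref{gap}, it sends inputs in $F^a$ to $F^a$, and it sends them to $F^a_-$ if one of them lies in $F^a_-$. So it descends to the level complexes, and $\HH_a$ is a unital associative ring. Commutativity is not automatic, because $\psi$ is not unique up to homotopy.

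\begin{lemma}\label{ring}
After replacing $\phi$ by an iterate, the following hold for every level $a$.
\begin{enumerate}[label=\arabic*)]
\item The ring $\HH_a$ is graded commutative. On $\HH_a$, the operation defined by any sphere with at most $2p$ inputs is the iterated product, up to sign.
\item The pairing $(b,c)\mapsto\int_Mbc$ between $H_a(k)$ and $H_a(-k)$ is perfect. For $k\neq0$ it is induced by the duality of bases in F2).
\end{enumerate}
\end{lemma}
\begin{proof}
Up to homotopy, two choices of $\psi$ differ by adding, on some of the ends, a function of the length coordinate that runs from $0$ to an integer. Let $\tau:CF(k)\to CF(k)$ be the operation defined by a cylinder with $\psi=kt+b(s)$, where $b$ runs from $0$ to $1$. Changing $\psi$ composes an operation with powers of $\tau$.

On $QH$ the map $\tau$ is induced by $\phi$, so it is the identity. For $k\neq0$, the proof of Lemma \ref{local} shows that $\tau(x^k)\mp x^k$ has smaller $\ell$ than $x^k$. Hence $\tau^2-1$ is nilpotent, and $\tau^{2p^j}=1$ once $p^j\geq|P|$. Replacing $\phi$ by $\phi^{2p^j}$ replaces $\tau$ by this power. The operations on $\HH_a$ then depend only on the weights. Part 1) follows by deforming and degenerating the domain.

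For 2), note that $F^a(-k)$ is the annihilator of $F^a_-(k)$, so $C_a(-k)$ is dual to $C_a(k)$. The homotopy in F2) descends to these complexes by \eqref{gap}.
\end{proof}

The conclusions of Lemma \ref{ring} persist under further iteration, and we assume them from now on.

\section{The $\Z/p$-equivariant cap product}
\subsection{The equivariant $p$-th power}
Let $R=\kk[t,\theta]$, with $|t|=2$, $|\theta|=1$ and $\theta^2=0$. Write $e_{2j}=t^j$ and $e_{2j+1}=t^j\theta$, and put $\ell(e_j)=j/2$. Let $\widehat R=R\otimes_{\kk[t]}\kk((t^{-1}))$.

The group $\Z/p$ acts on $CF(k)^{\otimes p}$ by cyclic permutation. We give $CF(k)^{\otimes p}\otimes R$ the usual differential computing group cohomology. Tensoring with $\widehat R$ instead gives the Tate complex. For $k\neq0$, set
\begin{equation}\label{nu}
\nu(x,k)=p\,d(x,k)-d(x,pk).
\end{equation}
We quote the following from Shelukhin and Zhao \cite{ShZ}. Their construction extends that of Seidel \cite{Sei} for $p=2$, and the monotone case is in \cite{She1}.
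\begin{enumerate}[label=E\arabic*)]
\item There is a $t$-linear differential $\partial_{eq}$ on $CF(pk)\otimes R$ that does not increase the action. It sends $ce_j$ to $\pm(\partial c)e_j$ plus terms involving $e_i$ with $i>j$.
\item There is a $t$-linear chain map $\PP:CF(k)^{\otimes p}\otimes R\to CF(pk)\otimes R$ that does not increase $\ell$. Its zero-energy part at each $x\in P$ induces an isomorphism on local Tate cohomology. That is,
\begin{equation}\label{leading}
\PP\big((x^k)^{\otimes p}e_j\big)=c\;x^{pk}e_{j+2\nu(x,k)}+(\text{terms of smaller }\ell),\qquad c\in\kk^\times .
\end{equation}
\end{enumerate}
The exponent in \eqref{leading} is forced by \eqref{ell}. All sums are finite by \eqref{estimate}.

Both maps count solutions of Floer's equation coupled to gradient trajectories of a $\Z/p$-invariant Morse function on $S^\infty$. For $\PP$, the domain is the $p$-fold cyclic cover of a cylinder, branched at one interior point and at the output. Both maps descend to the level complexes.

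The following is the growth of the shortest bar, as in \cite{She1,CGG1}. We include the proof because we also need its equivariant form.

\begin{lemma}\label{growth}
We have $\ell(\partial_{eq}c)\leq\ell(c)+\frac12-p\beta(k)$ for all $c\in CF(pk)\otimes R$. In particular, $\beta(pk)\geq p\beta(k)$.
\end{lemma}
\begin{proof}
Fix $x\in P$ and $j\in\{0,1\}$. Let $V\subset CF(k)$ be the subcomplex spanned by $x^k$ and $\partial x^k$. For $0<i<p$, the part of $V^{\otimes p}$ with exactly $i$ factors $\partial x^k$ is a free $\kk[\Z/p]$-module, so its Tate complex is acyclic. Adding corrections from these parts one at a time, we find
\[
b_{x,j}=(x^k)^{\otimes p}e_j+\sum_{0<i<p}c_ie_{j-i},
\]
where $c_i$ has $i$ factors $\partial x^k$, whose differential is a multiple of $(\partial x^k)^{\otimes p}e_{j-p+1}$.

By \eqref{beta}, the corrections have smaller $\ell$ than the first term, and the differential of $b_{x,j}$ has $\ell\leq\ell(b_{x,j})+\frac12-p\beta(k)$. By \eqref{leading}, $\ell(\PP b_{x,j})=\ell(b_{x,j})$. Moreover the $\PP b_{x,j}$ form a basis of $CF(pk)\otimes\widehat R$ over $\kk((t^{-1}))$ that is orthogonal for $\ell$. The inequality holds on this basis because $\PP$ is a chain map that does not increase $\ell$. Hence it holds everywhere. The last claim follows from E1).
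\end{proof}

Define
\[
S=\{k\neq0:\ \beta(k)>n+\tfrac12\}.
\]
A coefficient of $\partial$ or $\partial_{eq}$ between generators of the same level has energy less than $n+\frac12$. So for $k\in S$ the differentials of $C_a(k)$ and of $C_a(pk)\otimes R$ vanish. In that case we identify these complexes with their cohomology.

\subsection{The cap product}
\begin{prop}\label{cap}
Suppose $k,l,k+l\neq0$, and let $u\in C_a(l)$ be a cocycle of even degree. There is a $t$-linear chain map
\[
\textstyle\bigcap_u:C_a(pk)\otimes R\longrightarrow C_a(pk+pl)\otimes R
\]
with the following properties.
\begin{enumerate}[label=\arabic*)]
\item It sends $ce_j$ to $D_j(c)e_j$ plus terms involving $e_i$ with $i>j$, where $D_j$ induces multiplication by $\pm[u]^p$ on cohomology.
\item The map $\bigcap_u\circ\,\PP$ is $t$-linearly homotopic to $\PP\circ(u\,\cdot\,)^{\otimes p}$.
\end{enumerate}
\end{prop}
\begin{proof}
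Let $\Sigma=\mathbb CP^1\setminus\{0,1,\infty\}$, with coordinate $\zeta$, be the pair of pants with inputs of weight $k$ at $0$ and $l$ at $1$. For $z\in(-\infty,0]$, let $\Sigma_z\to\Sigma$ be the cyclic cover $w^p=\zeta-z$. Pull back $\psi$ to $\Sigma_z$. The resulting connection is flat and invariant under the deck group $\Z/p$, so \eqref{estimate} applies.

The surface $\Sigma_0$ is a cylinder with an input of weight $pk$ and an output of weight $pk+pl$. It has $p$ further inputs of weight $l$, placed at the $p$-th roots of unity. We count solutions on $\Sigma_0$ coupled to gradient trajectories on $S^\infty$, exactly as for $\PP$. On the two rotating ends we use the data defining $\partial_{eq}$. On the $p$ permuted ends we use the fixed data defining $\partial$. The data are chosen equivariantly, which is possible because $\Z/p$ acts freely on $S^\infty$. They are also chosen invariant under the shift of $S^\infty$, which gives $t$-linearity.

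The count descends to the level complexes. There $u^{\otimes p}$ is an invariant cocycle, and inserting it gives the chain map $\bigcap_u$. The terms that preserve $j$ come from constant trajectories on $S^\infty$. They form the non-equivariant operation of $\Sigma_0$, so 1) follows from Lemma \ref{ring}.

For $z<0$, the surface $\Sigma_z$ has $p$ inputs of weight $k$ and $p$ inputs of weight $l$, and each set is permuted freely. This family has two degenerations.
\begin{itemize}
\item As $z\to0$, the branch point moves into the input end of $\Sigma$ at $0$. The cover breaks into the domain of $\PP$ followed by $\Sigma_0$. The trajectory on $S^\infty$ breaks at the same time, so this boundary contributes $\bigcap_u\circ\,\PP$.
\item As $z\to-\infty$, the branch point moves into the output end. The cover breaks into $p$ disjoint copies of $\Sigma$ followed by the domain of $\PP$. On each copy of $\Sigma$ we use the data defining the product, independently of $S^\infty$. This boundary contributes $\PP\circ(u\,\cdot\,)^{\otimes p}$.
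\end{itemize}
Extend the data equivariantly over the family and count rigid solutions, with $u^{\otimes p}$ inserted. The remaining boundary points of the one-dimensional moduli spaces come from breaking at the ends, and they give the two differentials. There are $2p$ inputs, so the count descends to the level complexes. It is the homotopy in 2).
\end{proof}

\subsection{An index inequality}
\begin{prop}\label{index}
Let $k,k+l\in S$ with $l\neq0$. Let $u\in H_a(l)$ be homogeneous of even degree, with $u^p=0$. Suppose that multiplication by $u$,
\[
T:H_a(k)\longrightarrow H_a(k+l),
\]
has rank $\rho\geq1$. Then there are $\rho$-element subsets $X,Y\subset P$ such that the minor of $T$ with columns $\{x^k\}_{x\in X}$ and rows $\{y^{k+l}\}_{y\in Y}$ is nonzero, and
\[
\sum_{y\in Y}\nu(y,k+l)>\sum_{x\in X}\nu(x,k).
\]
\end{prop}
\begin{proof}
Among the nonzero $\rho\times\rho$ minors of $T$, choose one that maximizes $\sum_Y\ell(y^{k+l})-\sum_X\ell(x^k)$.

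The differential of $C_a(k)$ vanishes. So the Tate cohomology of $C_a(k)^{\otimes p}$ has the basis $(x^k)^{\otimes p}$, $(x^k)^{\otimes p}\theta$ over $\kk((t^{-1}))$, where $a(x)=a$. The same holds for $k+l$. In these bases $T^{\otimes p}$ acts by $T'=T^{(p)}\oplus T^{(p)}$, where $T^{(p)}$ is obtained by raising the entries of $T$ to the $p$-th power. This is because the mixed terms of a $p$-th tensor power lie in free $\kk[\Z/p]$-modules.

Let $\PP_1$ and $\PP_2$ be the maps induced by $\PP$ on Tate cohomology in weights $k$ and $k+l$. By \eqref{leading}, $\PP_i=L_i(1+E_i)$, where $E_i$ strictly lowers $\ell$ and $L_i$ is a diagonal matrix preserving $\ell$. The entries of $L_1$ are nonzero multiples of $t^{\nu(x,k)}$, and those of $L_2$ are nonzero multiples of $t^{\nu(y,k+l)}$. Proposition \ref{cap} gives
\[
\textstyle\bigcap_u=\PP_2\,T'\,\PP_1^{-1}.
\]

Now take exterior powers of order $2\rho$. Define the norm of a linear map $A$ to be $\max_{c\neq0}\big(\ell(Ac)-\ell(c)\big)$. Then $\wedge^{2\rho}\bigcap_u$ differs from $\wedge^{2\rho}(L_2T'L_1^{-1})$ by a map of strictly smaller norm. Every nonzero $2\rho\times2\rho$ minor of $T'$ is a product of two $\rho\times\rho$ minors of $T^{(p)}$. So, by the choice of $X$ and $Y$, the norm of $\wedge^{2\rho}T'$ is attained at the minor with columns $X\sqcup X\theta$ and rows $Y\sqcup Y\theta$. The corresponding minor of $\bigcap_u$ is therefore
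\begin{equation}\label{minor}
c\,t^{\,2\sum_Y\nu(y,k+l)-2\sum_X\nu(x,k)}+(\text{lower powers of }t),\qquad c\neq0 .
\end{equation}

On the other hand, the entries of $\bigcap_u$ are polynomials in $t$. Since $u^p=0$, Proposition \ref{cap} 1) shows that $\bigcap_u(x^{pk}\theta)$ is divisible by $t$. So the minor \eqref{minor} is a polynomial divisible by $t$, and its degree is positive.
\end{proof}

\section{Factoring the unit through the level rings}
\subsection{Recurrent iterates}
Let $\Theta$ be the point of a torus $(\R/\Z)^D$ whose coordinates are all the numbers $\alpha_{x,i}$ and $\Delta(x)/2N$, for $x\in P$. Let $G$ be the closure of $\Z\Theta$. After passing to an iterate, $G$ is connected, and further iteration does not change it. Both $\{k\Theta:k\geq k_0\}$ and $\{k\Theta:k\leq-k_0\}$ are dense in $G$, for every $k_0$.

\begin{lemma}\label{dense}
Let $U\subset G\times G$ be open and nonempty. There are integers $k>0>l$, with $m=k+l$ positive and as large as we wish, such that $(k\Theta,l\Theta)\in U$ and $k,l,m,-m\in S$.
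\end{lemma}
\begin{proof}
Let $E>0$ be the energy of a nonzero coefficient of $y^j$ in $\partial x^j$. If $a(x)\neq a(y)$, then $E\geq\delta-n>1$. If $a(x)=a(y)$, then \eqref{ell} and \eqref{degree} give
\[
E\equiv\tfrac j2\big(\Delta(x)-\Delta(y)\big)\pmod N .
\]
So $E/N$ modulo $1$ equals $\xi_{xy}(j\Theta)$, for a character $\xi_{xy}:G\to\R/\Z$ that depends only on $x$ and $y$. If $\xi_{xy}$ is trivial, then $E\geq1$.

For small $\epsilon\in(0,1)$, let $W\subset G\times G$ consist of the pairs $(g,g')$ such that each nontrivial $\xi_{xy}$ is at distance more than $\epsilon$ from $0$ at $g$, at $g'$ and at $g+g'$. This set is open and nonempty. If $(k_1\Theta,l_1\Theta)\in W$ and $k_1,l_1,k_1+l_1\neq0$, then $\beta\geq\epsilon$ at $k_1$, $l_1$ and $\pm(k_1+l_1)$.

Choose $L$ so large that $p^L\epsilon>n+\frac12$ and $p^LW=G\times G$. The second condition can be met because $G\times G$ is a torus and $W$ contains a ball. The set of points of $W$ whose $p^L$-th multiple lies in $U$ is then open and nonempty. By density it contains some $(k_1\Theta,l_1\Theta)$ with $l_1<0$ and $k_1$ arbitrarily large compared to $|l_1|$. Take $k=p^Lk_1$ and $l=p^Ll_1$, and apply Lemma \ref{growth} $L$ times.
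\end{proof}

\subsection{Characters}
Let $QH^0$ be the part of $QH$ of degree $0\in\Z/2N$. It is a finite-dimensional commutative $\kk$-algebra. Each character $\chi:QH^0\to\kk$ has an associated primitive idempotent $1_\chi$.

\begin{lemma}\label{nonnil}
After replacing $\phi$ by an iterate, for every $\chi$ there are a level $a$ and a non-nilpotent element $s\in H_a(1)$ of degree $0$ with $1_\chi s=s$.
\end{lemma}
\begin{proof}
Let $a$ be the least level such that, for some $k\geq1$, the class $1_\chi$ has a representing cocycle $\sigma\in F^a(k)$. Multiplying $\sigma$ by a Morse cocycle representing $1_\chi$, we may assume that its class $s\in H_a(k)$ satisfies $1_\chi s=s$.

The power $\sigma^j\in F^a(jk)$ again represents $1_\chi$. If $s^j=0$, then $1_\chi$ has a representative in $F^a_-(jk)$. This contradicts the choice of $a$, as $1_\chi\neq0$. Finally, replace $\phi$ by $\phi^{k'}$, where $k'$ is a common multiple of the integers $k$ obtained for the various $\chi$, and replace each $s$ by the corresponding power.
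\end{proof}

\begin{thm}\label{invert}
Assume $N\geq n-1$. For every character $\chi$ of $QH^0$ there are a level $a$, an integer $K>0$, and classes $u\in H_a(K)$ and $v\in H_a(-K)$ of degree $0$, such that $\chi(vu)\neq0$.
\end{thm}
\begin{proof}
Take $a$ and $s$ from Lemma \ref{nonnil}. The proof has four steps.

\emph{Step 1: extending $\chi$.} The ring $\HH_a/(s-1)$ is the colimit of the spaces $H_a(k)$ under multiplication by $s$. It is finite-dimensional because $\dim H_a(k)\leq|P|$, and nonzero because $s$ is not nilpotent. So its degree $0$ part has a character $\tilde\chi$. We regard $\tilde\chi$ as a linear functional on $\HH_a$ that vanishes in degrees other than $0\in\Z/2N$. Since $\tilde\chi(s)=1$, we have $\tilde\chi(1_\chi)=1$. Hence $\tilde\chi$ restricts to $\chi$ on $QH^0$.

Let $\mathfrak m\subset\HH_a$ be the radical of the bilinear form $\tilde\chi(bc)$, and put $\mathbb F=\HH_a/\mathfrak m$. This ring is graded by $\Z/2N$, its degree $0$ part is $\kk$, and every nonzero homogeneous element is invertible. Odd elements square to zero, as $p$ is odd. So $\mathbb F$ is one-dimensional in the degrees belonging to a subgroup $2r\Z/2N\Z$, where $r$ divides $N$, and is zero in all other degrees. Put $\rho=N/r=\dim\mathbb F$. For large $m$, the map $H_a(m)\to\mathbb F$ is onto.

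Suppose that some homogeneous $b\in H_a(-j)$ with $j>0$ lies outside $\mathfrak m$. Then $v=b^\rho$ and $u=s^{j\rho}$ have the required properties. We therefore assume
\begin{equation}\label{contra}
H_a(-j)\subset\mathfrak m\qquad\text{for all }j>0,
\end{equation}
and derive a contradiction.

\emph{Step 2: choosing iterates.} The $\alpha_{x,i}$ are irrational. So there is an arbitrarily small vector $\gamma\in\mathrm{Lie}(G)\subset\R^D$ whose coordinates $\gamma_{x,i}$ corresponding to the $\alpha_{x,i}$ are all nonzero. If $d\phi_x$ has $2r_x$ eigenvalues on the unit circle, put
\[
d_0(x)=\#\{i:\gamma_{x,i}<0\}+\frac{n-r_x}2\ \in\ \tfrac12\Z_{\geq0}.
\]
Apply Lemma \ref{dense} to a small neighbourhood of $(\gamma,\gamma)$. We get $k>0>l$ and a large $m=k+l$, with $k,l,\pm m\in S$. For $j\in\{k,l,m,pm\}$, the point $j\Theta$ has a small lift $\gamma(j)\in\R^D$ whose coordinates $\gamma(j)_{x,i}$ have the same signs as the $\gamma_{x,i}$. These lifts satisfy $\gamma(m)=\gamma(k)+\gamma(l)$ and $\gamma(pm)=p\gamma(m)$. By \eqref{dformula},
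\begin{equation}\label{near}
d(x,j)=d_0(x)+\sum_i\gamma(j)_{x,i},
\end{equation}
and we may assume that $|d(x,j)-d_0(x)|<\frac14$.

It follows from \eqref{nu} and the identity $d(x,-j)=n-d(x,j)$ that
\begin{equation}\label{nus}
\nu(x,m)=(p-1)d_0(x),\qquad\nu(x,-m)=(p-1)\big(n-d_0(x)\big).
\end{equation}
Also $m\Delta(x)$ is close to $0$ modulo $2N$. Since $|x^m|$ and $2d_0(x)$ are integers, \eqref{degree} gives
\begin{equation}\label{deg0}
|x^m|\equiv2d_0(x)\pmod{2N}.
\end{equation}

\emph{Step 3: there is an $x$ of level $a$ with $d_0(x)=0$ and $\tilde\chi(x^m)\neq0$.} By Lemma \ref{ring} 2), there is a class $w\in H_a(-2m)$, of degree $2n$, such that
\[
\int_Mwc=\tilde\chi(c)\qquad\text{for all }c\in H_a(2m).
\]
For $c\in H_a(4m)$ we have $\int_Mw^2c=\tilde\chi(wc)$, which vanishes by \eqref{contra}. Hence $w^2=0$.

Multiplication by $w$ maps $H_a(m)$ to $H_a(-m)$. Up to the signs of its rows, its matrix is $\big(\tilde\chi(x^m\cdot y^m)\big)$, which has rank $\rho$. Proposition \ref{index} and \eqref{nus} give $\rho$-element sets $X,Y$, for which the corresponding minor is nonzero, such that
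\begin{equation}\label{sum}
\sum_{x\in X}d_0(x)+\sum_{y\in Y}d_0(y)<\rho n .
\end{equation}

Because the minor is nonzero, $\{x^m\}_{x\in X}$ maps to a homogeneous basis of $\mathbb F$. By \eqref{deg0}, the numbers $d_0(x)$ with $x\in X$ are then distinct non-negative multiples of $r$. If none of them is zero, their sum is at least
\begin{equation}\label{count}
r+2r+\dots+\rho r=\frac{\rho(N+r)}2\geq\frac{\rho(N+1)}2\geq\frac{\rho n}2 .
\end{equation}
The same holds for $Y$. So \eqref{sum} forces $d_0(x)=0$ for some $x\in X\cup Y$. This $x^m$ has degree $0$ and nonzero image in $\mathbb F$, which means that $\tilde\chi(x^m)\neq0$.

\emph{Step 4: the contradiction.} Among the points found in Step 3, choose $x$ with $d(x,m)$ minimal. As $d_0(x)=0$, equation \eqref{near} gives $d(x,k)+d(x,l)=d(x,m)$. Since $k,l,m\in S$, Lemma \ref{local} gives an identity in $H_a(m)$:
\[
x^k\cdot x^l=\pm x^m+\sum_yc_y\,y^m,
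\]
where each $y$ in the sum has $d(y,m)<d(x,m)<\frac14$. Every such $y$ has $d_0(y)=0$, so $\tilde\chi(y^m)=0$ by minimality. Therefore $\tilde\chi(x^k\cdot x^l)\neq0$, and $x^l\notin\mathfrak m$. Since $l<0$, this contradicts \eqref{contra}.
\end{proof}

\begin{rmk}\label{limits}
The hypothesis $N\geq n-1$ is used only in the last inequality of \eqref{count}. The case $N=n-1$ depends on the strictness in Proposition \ref{index}, that is, on the value of the cap product at $t=0$. Non-degeneracy is essential in Step 4, where a positive and a negative iterate of one point both behave like a maximum. The negative iterates of a degenerate maximum behave like minima.
\end{rmk}

\section{Proof of the main theorem}
\begin{prop}\label{depth}
Assume $N\geq n-1$, and let $l\geq1$. Every coboundary $z\in CF(l)$ has a primitive $y'$ with $\ell(y')\leq\ell(z)+3n$.
\end{prop}
\begin{proof}
Theorem \ref{invert} remains true if $u$ and $v$ are replaced by $u^j$ and $v^j$. So $K$ can be taken as large as we like. The products $vu$, one for each $\chi$, lie in no common maximal ideal of $QH^0$. Absorbing coefficients from $QH^0$ into the classes $u$, we obtain
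\[
1=\sum_iv_iu_i,\qquad u_i\in H_{a_i}(K_i),\quad v_i\in H_{a_i}(-K_i),
\]
where all the classes have degree $0$ and all the $K_i$ are very large compared to $l$.

Lift these classes to chains $\hat u_i\in F^{a_i}(K_i)$ and $\hat v_i\in F^{a_i}(-K_i)$ whose differentials lie in $F^{a_i}_-$. Dropping the index $i$, \eqref{gap} gives
\begin{equation}\label{lifts}
\begin{aligned}
\ell(\hat u)&\leq Ka+n, & \ell(\partial\hat u)&\leq Ka-K\delta+n,\\
\ell(\hat v)&\leq-Ka+n, & \ell(\partial\hat v)&\leq-Ka-K\delta+n.
\end{aligned}
\end{equation}
On nonzero chains of $CF(l)$, the function $\ell$ is bounded above and below independently of $K$. By \eqref{estimate} and \eqref{lifts}, an operation with inputs $\hat v$, $\hat u$ and a chain of $CF(l)$ therefore vanishes when $\hat u$ or $\hat v$ is replaced by its differential. We use this below without further comment.

Let $z=\partial y$. The chain $\sum_i\hat v_i\hat u_i\in CF(0)$ is a cocycle representing $1$, and $\ell\leq n$ on $CF(0)$. By F1), the difference $z-\sum_i(\hat v_i\hat u_i)z$ has a primitive with $\ell\leq\ell(z)+n$. The associativity homotopy gives a primitive of $(\hat v\hat u)z-\hat v(\hat uz)$ with $\ell\leq\ell(z)+2n$. It remains to treat $\hat v(\hat uz)$, and there are two cases.

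Suppose $\ell(z)<la-n$. Then $\hat uz\in F^a_-(K+l)$. By \eqref{gap}, $\ell(\hat v(\hat uz))\leq la-K\delta+2n$, so $\hat v(\hat uz)=0$.

Suppose $\ell(z)\geq la-n$. We have $\ell(\hat uy)\leq Ka+n+\ell(y)$. Generators of $CF(K+l)$ of level greater than $a$ have $\ell\geq(K+l)(a+\delta)$. As $K$ is large, $\hat uy$ lies in $F^a(K+l)$. Now \eqref{gap} improves the estimate to $\ell(\hat uy)\leq(K+l)a+n$. Hence $\hat v(\hat uy)$ is a primitive of $\hat v(\hat uz)$ with
\[
\ell\big(\hat v(\hat uy)\big)\leq la+2n\leq\ell(z)+3n .
\]
Adding up these primitives gives $y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{growth}, $\beta(p^j)\geq p^j\beta(1)$. Choose $l=p^j$ with $\beta(l)>3n+\frac12$. If $z\in CF(l)$ were a nonzero coboundary, then Proposition \ref{depth} and \eqref{beta} would give
\[
\ell(z)\leq\ell(y')+\tfrac12-\beta(l)<\ell(z),
\]
which is absurd. So the differential of $CF(l)$ vanishes, and $|P|=\dim CF(l)=\dim H^*(M;\kk)$. As noted at the start of Section 2, this proves the theorem.
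\end{proof}

\section{Applications and examples}
\subsection{The Conley conjecture}
\begin{proof}[Proof of Corollary \ref{conley}]
Suppose that $\phi$ is strongly non-degenerate and has finitely many periodic points. A nonzero class in $H^1(M;\mathbb F_p)$ defines a connected cyclic cover $\widetilde M\to M$ of degree $p$. It is monotone, with the same $N$. The pulled-back Hamiltonian generates a strongly non-degenerate map $\tilde\phi$, and $P_k(\tilde\phi)$ is the preimage of $P_k(\phi)$. Theorem \ref{main}, applied to both manifolds, gives
\[
\dim H^*(\widetilde M;\mathbb F_p)=p\dim H^*(M;\mathbb F_p).
\]
The local system $\mathbb F_p[\Z/p]$ on $M$ is an iterated extension of $p$ trivial systems. So $\dim H^j(\widetilde M;\mathbb F_p)\leq p\dim H^j(M;\mathbb F_p)$ for every $j$. This inequality is strict for $j=0$, which is a contradiction.
\end{proof}

Let $M$ be an $S^2$-bundle over a surface of positive genus, with a symplectic form for which the fibres are symplectic. Then $\pi_2(M)$ is generated by the fibre, so $M$ is monotone with $N=2$, and Corollary \ref{conley} applies. It also applies to $\mathbb CP^r\times B$ for every $r\geq1$, where $B$ is symplectically aspherical of real dimension $2$ or $4$ and $b_1(B)>0$.

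\subsection{Cubics and intersections of two quadrics}
The condition $N\geq n-1$ holds for every monotone $4$-manifold, and for every monotone $6$-manifold with $N\geq2$. For $n\geq2$, a smooth cubic in $\mathbb CP^{n+1}$ and a smooth intersection of two quadrics in $\mathbb CP^{n+2}$ both have $N=n-1$. They are simply connected, so all their orbits are contractible.

Thus a strongly non-degenerate Hamiltonian diffeomorphism of one of the following manifolds either has infinitely many periodic points, or has exactly the listed number of periodic points, all of them fixed.
\begin{center}
\begin{tabular}{l|c}
$M$ & number\\ \hline
monotone del Pezzo surface of degree $d$ & $12-d$\\
intersection of two quadrics in $\mathbb CP^5$ & $8$\\
cubic threefold & $14$\\
cubic fourfold & $27$
\end{tabular}
\end{center}
The two threefolds have $b_3\neq0$, so their even quantum cohomology is not semisimple for any bulk deformation. We do not know whether the second alternative ever occurs on them.

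\end{document}
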